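\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\Mo}{M^\circ}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rmax}{max}

\title{Rooftop envelopes in conformal geometry and conic metrics of constant $\sigma_{n/2}$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g)$ be a closed manifold of dimension $n=2k\geq4$ that is four-dimensional or locally conformally flat. We determine exactly which configurations of cone points are realized by an admissible conformal metric of constant $\sigma_k$-curvature. Apart from the known examples on the sphere with two cone points, the metric is unique up to scale. This extends the theorem of Troyanov and Luo--Tian to all even-dimensional spheres, and settles the $\sigma_2$-Yamabe problem on conic four-spheres studied by Fang and Wei. Following Darvas' approach to singular K\"ahler spaces, we use rooftop envelopes in place of a regularity theory for geodesics. We also obtain a sharp Moser--Trudinger--Onofri inequality for these metrics.
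\end{abstract}

\section{Introduction}

The model for our results is the two-sphere. Prescribe $N\geq3$ points and cone angles $2\pi(1-b_i)$, with $0<b_i<1$. A conformal metric of curvature one with these singularities exists if and only if
\begin{equation}\label{eq:troyanov}
0<2-\sum_i b_i<2-2\max_i b_i,
\end{equation}
and it is then unique. Sufficiency is due to Troyanov \cite{Tr}, necessity and uniqueness to Luo--Tian \cite{LT}.

In dimension $n=2k$, the fully nonlinear counterpart of the Gauss curvature is the $k$-th elementary symmetric function of the Schouten tensor \cite{Vi}. On smooth four-manifolds, conformal metrics for which it is a positive constant were constructed by Chang--Gursky--Yang \cite{CGY1,CGY2}. Gursky--Streets \cite{GS} proved their uniqueness by introducing geodesics in the conformal class, and He \cite{He} established the $C^{1,1}$ regularity of these geodesics.

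Cone points arise naturally for this equation: by \cite{CHY,HLT}, a non-removable isolated singularity of a conformally flat solution is conical. Fang and Wei \cite{FW1,FW2} took up the problem of deciding which cone data occur on $S^4$. They found a necessary condition, showed that equality in it forces a rotationally symmetric metric with two cone points, and studied degenerations to this case. To our knowledge these are the strongest results available, and neither an existence criterion nor uniqueness is known for three or more cone points.

We solve this problem on all closed four-manifolds and on all even-dimensional spheres (Theorem \ref{thm:main}). The answer has the form \eqref{eq:troyanov}, with each $b_i$ replaced by the curvature mass of its cone point.

The method comes from Darvas' work on log Fano pairs \cite{Da}, of which the conic spheres in \eqref{eq:troyanov} are the simplest examples. There the formula
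\begin{equation}\label{eq:d1}
d_1(u_0,u_1)=I(u_0)+I(u_1)-2I(P(u_0,u_1)),
\end{equation}
where $I$ is the Monge--Amp\`ere energy and $P$ is the rooftop envelope, is taken as a definition. No regularity of geodesics is then required on the singular space. One needs only approximation by smooth structures, and the fact that the measure of $P(u_0,u_1)$ splits between two contact sets. For recent existence and uniqueness results on the K\"ahler side, see \cite{Liu,LSWZ}.

We show that this mechanism also works in conformal geometry. What we use from \eqref{eq:d1} is the derivative of $\tau\mapsto I(P(u_0,u_1-\tau))$, which is determined by the masses of the contact sets. These masses still make sense in the presence of cone points (Theorem \ref{thm:rooftop}), and they control the initial velocity of a weak geodesic. Combined with a convexity theorem for the volume (Theorem \ref{thm:convex}), this gives uniqueness and the sharp obstruction. A blow-up argument shows that there is no other obstruction.

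\section{Main results}

Throughout, $(M,g)$ is closed and connected, of dimension $n=2k\geq4$, and \emph{either $n=4$ or $g$ is locally conformally flat}. The Schouten tensor of $g$ is $A_g=\frac1{n-2}\big(\Ric_g-\frac{R_g}{2(n-1)}g\big)$, and that of $g_u=e^{-2u}g$ is
$$A_u=A_g+\nabla^2u+du\otimes du-\tfrac12|du|^2g.$$
Let $\Gamma$ be the cone of symmetric forms whose eigenvalues satisfy $\sigma_1,\dots,\sigma_k>0$. We call $u$, or $g_u$, \emph{admissible} if $A_u\in\Gamma$ everywhere. Put
$$S(u)=c_n\,\sigma_k(g^{-1}A_u).$$
We identify functions with measures using $d\mathrm{vol}_g$. Thus $S(u)=c_n\sigma_k(g_u^{-1}A_u)\,d\mathrm{vol}_{g_u}$, and we fix $c_n$ so that the round sphere has mass $2$. By the Chern--Gauss--Bonnet formula,
$$\kappa=\int_MS(u)$$
does not depend on $u\in C^\infty(M)$ \cite{Vi}. If $n=4$, then $\kappa=\frac1{2\pi^2}\int_M\sigma_2(g^{-1}A_g)$.

Fix distinct points $Z=\{p_1,\dots,p_N\}$ and let $\Mo=M\setminus Z$. Let $r:\Mo\to(0,1]$ be smooth and equal to the distance from $Z$ near $Z$. For $b\in(0,2)^N$, the space of \emph{conic potentials} is
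$$\cH_b=\{u\in C^\infty(\Mo)\text{ admissible}:\ u-b_i\log r\text{ is bounded near each }p_i\}.$$
The metrics $g_u$ have cone points when $b\in(0,1)^N$. Larger values of $b_i$ are used only in the proofs. Define
$$m(c)=\frac{\int_0^c\big(x(2-x)\big)^{k-1}dx}{\int_0^1\big(x(2-x)\big)^{k-1}dx},\qquad V(b)=\kappa-\sum_{i=1}^Nm(b_i).$$
Then $m$ increases on $[0,2]$ and $m(2-c)=2-m(c)$. We will see that $\int_{\Mo}S(u)=V(b)$ for $u\in\cH_b$. Hence, for $b\in(0,1)^N$, the conic metrics of unit volume and constant $\sigma_k$-curvature are the solutions of
\begin{equation}\label{eq:main}
S(u)=V(b)\,e^{-nu},\qquad u\in\cH_b.
\end{equation}

On the round sphere with $N\in\{1,2\}$, solutions are radial \cite{Li}, and they exist exactly when $N=2$ and $b_1=b_2$ \cite{CHY}. The remaining cases are described by the condition
\begin{equation}\tag{R}\label{eq:R}
(M,g)\text{ is not conformal to the round sphere, or }N\geq3.
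\end{equation}

\begin{theorem}\label{thm:main}
Suppose $N\geq1$, $b\in(0,1)^N$, and \eqref{eq:R} holds. Then \eqref{eq:main} has a solution if and only if $[g]$ contains a smooth admissible metric and
\begin{equation}\label{eq:criterion}
0<\kappa-\sum_im(b_i)<2-2\max_im(b_i).
\end{equation}
The solution is unique.
\end{theorem}

In particular, existence does not depend on the position of the points. For $k=1$ one has $m(c)=c$, so the next statement is the exact analogue of \eqref{eq:troyanov}. Its case $n=4$ is the problem of \cite{FW1}.

\begin{corollary}
On the round sphere $S^{2k}$ with $N\geq3$ and $b\in(0,1)^N$, equation \eqref{eq:main} has a solution if and only if $\sum_im(b_i)<2$ and $m(b_j)<\sum_{i\neq j}m(b_i)$ for every $j$. The solution is unique.
\end{corollary}

By \cite{CGY1}, a conformal class on a four-manifold contains an admissible metric if and only if its Yamabe constant and $\kappa$ are both positive. This gives a conic version of the theorems of \cite{CGY2,GS}.

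\begin{corollary}
Suppose $n=4$, $N\geq 1$, $b\in(0,1)^N$, and \eqref{eq:R} holds. Then \eqref{eq:main} has a solution if and only if the Yamabe constant of $[g]$ is positive and \eqref{eq:criterion} holds, where $m(c)=\frac12(3c^2-c^3)$.
\end{corollary}

For example, the Fubini--Study conformal class on $\mathbb{CP}^2$ has $\kappa=3/2$. It contains a solution with one cone point precisely when $3b^2-b^3<1$.

Finally, solutions minimize the analogue of the Ding functional. For smooth locally conformally flat metrics, see \cite{GW2}.

\begin{theorem}\label{thm:onofri}
Suppose $b\in(0,1)^N$ and $u$ solves \eqref{eq:main}. If $v\in C_c^\infty(\Mo)$ and $u+v$ is admissible, then
$$\frac1n\log\int_{\Mo}e^{-nv}\,d\mathrm{vol}_{g_u}\leq-\frac1{V(b)}\int_0^1\!\!\int_{\Mo}v\,S(u+tv)\,dt.$$
\end{theorem}

\section{Preliminaries}

In this section and the next, $N=0$ is allowed.

\subsection{The admissible cone}

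Recall that $\Gamma$ is an open convex cone containing the positive definite forms, and that $\Gamma+\overline\Gamma\subset\Gamma$. The function $\sigma_k^{1/k}$ is concave on $\overline\Gamma$ and vanishes on $\partial\Gamma$. This yields the \emph{touching principle}: if $u$ is admissible and $u-v$ has a local maximum at $x$, then $A_v\geq A_u$ at $x$, so $v$ is admissible at $x$ and $S(v)(x)\geq S(u)(x)$.

Two further facts use $n=2k$. Since $(-1,1,\dots,1)\in\partial\Gamma$, decomposing into forms of rank one gives
\begin{equation}\label{eq:cone1}
B\geq0\quad\Longrightarrow\quad\tfrac12(\tr B)g-B\in\overline\Gamma.
\end{equation}
The supporting hyperplane of $\Gamma$ at that point has normal $(n-1,1,\dots,1)$. This gives the inequality of \cite{GVW}:
\begin{equation}\label{eq:cone2}
A\in\overline\Gamma\quad\Longrightarrow\quad(n-2)A+(\tr A)g\geq0.
\end{equation}

\begin{lemma}\label{lem:compose}
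Let $F:\RR^l\to\RR$ be smooth, convex and nondecreasing in each variable, with $F(x_1+c,\dots,x_l+c)=F(x)+c$. If $u_1,\dots,u_l$ are admissible, then so is $u=F(u_1,\dots,u_l)$, and
$$S(u)^{1/k}\geq\sum_iF_i\,S(u_i)^{1/k},\qquad \Ric(g_u)\geq(n-1)\sum_{i,j}F_{ij}\,du_i\otimes du_j.$$
\end{lemma}

\begin{proof}
The forms $Q=\sum F_{ij}du_i\otimes du_j$ and $B=\sum F_i(du_i-du)\otimes(du_i-du)$ are nonnegative. Since $\sum F_i=1$, the chain rule gives
$$A_u=\sum_iF_iA_{u_i}+Q+\tfrac12(\tr B)g-B.$$
Admissibility and the first inequality follow from \eqref{eq:cone1} and concavity. Also $A_u-Q\in\Gamma$, so \eqref{eq:cone2} gives
\[\Ric(g_u)=(n-2)A_u+(\tr A_u)g\geq(n-2)Q+(\tr Q)g\geq(n-1)Q.\qedhere\]
\end{proof}

The lemma applies to convex combinations and to the regularized maximum $\rmax_\varepsilon$ of \cite[Lemma I.5.18]{De2}. The latter satisfies $\max\leq\rmax_\varepsilon\leq\max+\varepsilon$ and $\rmax_\varepsilon(x)=x$. An argument that is smaller than another by more than $2\varepsilon$ can be omitted.

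Suppose $u\in\cH_b$. For large $K$, the function $Kr^2$ is admissible on a small ball about $p_i$. Replacing $u$ on these balls by $\rmax_1(u,Kr^2-C)$, with $C$ large, gives a smooth admissible function on $M$. So the first condition in Theorem \ref{thm:main} is necessary. As our statements depend only on $[g]$, \emph{we assume from now on that $g$ is admissible}. Constants are then admissible functions.

\subsection{Local estimates and the smooth equation}

We use the local estimates of Guan--Wang in the form given by S.~Chen.

\begin{theorem}[\cite{GW1}, {\cite[Theorem 1]{Ch}}]\label{thm:local}
Let $u$ be a smooth admissible solution of $S(u)^{1/k}=G(x,u)$ on a geodesic ball, with $G$ smooth and positive. Then $|\nabla u|^2+|\nabla^2u|\leq C$ on the concentric ball of half the radius. The constant depends only on the geometry of the ball and on a bound for $G$ and its derivatives of order at most two at the points $(x,u(x))$.
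\end{theorem}

No positive lower bound for $G$ is needed. When one is available, the Evans--Krylov and Schauder theorems give higher interior estimates, and we use these without comment to pass to limits.

\begin{lemma}\label{lem:smooth}
Let $f\in C^\infty(M)$ be positive. For each $\beta>0$, the equation $S(u)=e^{\beta u}f$ has a unique smooth admissible solution. If $\int_Mf=\kappa$, then $S(u)=f$ has a smooth admissible solution.
\end{lemma}

\begin{proof}
The touching principle gives uniqueness, and shows that $e^{\beta u}$ lies between the extreme values of $S(0)/f$. The linearized equation is elliptic with negative zeroth order coefficient, hence invertible. With Theorem \ref{thm:local}, the continuity method along $f^tS(0)^{1-t}$ gives existence. The bounds on $e^{\beta u}$ and on the derivatives of $u$ are uniform as $\beta\to0$. A subsequence of $u-\sup u$ therefore converges to a solution of $S(u)=\lambda f$, and integration gives $\lambda=1$.
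\end{proof}

We also need two classification results.

\begin{theorem}[\cite{LL,Li}]\label{thm:liouville}
Consider admissible $C^2$ solutions of $S(u)=e^{-nu}$ for the Euclidean metric. If $u$ is a solution on $\RR^n$, then $g_u$ is a round sphere minus a point. If $u$ is a solution on $\RR^n\setminus\{0\}$ that is unbounded near $0$, then $u$ is radial.
\end{theorem}

\subsection{Barriers and mass at a cone point}

Let $B_\rho$ be the ball of radius $\rho$ about a point $p\in Z$. If $u=\phi(\log r)$, with $\phi'$ and $\phi''$ bounded, and $q=\frac12\phi'(2-\phi')$, then
\begin{equation}\label{eq:radial}
r^2A_u=(\phi''-q)\,dr^2+q\,(g-dr^2)+O(r^2),\qquad r^nS(u)=\frac{m'(\phi')\,\phi''}{|S^{n-1}|}+O(r^2).
\end{equation}
The errors vanish for the Euclidean metric. The second formula follows from the first because $\binom{n-1}{k}=\binom{n-1}{k-1}$. Its constant is fixed by the round potential $\log(1+r^2)$, which has mass $2=m(2)$.

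For $c\in(0,2)$ and $a\in(0,1]$, set
$$\theta^\pm_{c,a}=c\log r\pm r^a.$$
By \eqref{eq:radial}, there is $\rho_0>0$ such that, for $0<r\leq\rho_0$,
\begin{equation}\label{eq:barrier}
\theta^+_{c,a}\text{ is admissible},\qquad C^{-1}r^{a-n}\leq S(\theta^+_{c,a})\leq Cr^{a-n},\qquad S(\theta^-_{c,a})<0.
\end{equation}
For fixed $a$, the constants here and in the next lemma are uniform for $c$ in a compact subset of $(0,2)$. They are also uniform when $g$ is replaced by $\lambda^2g$ with $\lambda\geq1$.

\begin{lemma}\label{lem:tip}
Let $u$ be admissible on $\overline B_\rho\setminus\{p\}$, with $u-c\log r$ bounded and $\rho\leq\rho_0$.

\noindent(i) The supremum of $u-\theta^-_{c,a}$ is attained on $\partial B_\rho$.

\noindent(ii) If $S(u)\leq\Lambda r^{2a-n}$ and $\rho\leq\rho_1(\Lambda)$, then $\osc_{B_\rho}(u-c\log r)\leq\osc_{\partial B_\rho}u+2$.
\end{lemma}

\begin{proof}
The function $u-\theta^-_{c-\varepsilon,a}$ tends to $-\infty$ at $p$. It has no interior maximum, since $\theta^-_{c-\varepsilon,a}$ is nowhere admissible. Letting $\varepsilon\to0$ proves (i). Similarly $\theta^+_{c+\varepsilon,a}-u$ tends to $-\infty$ at $p$. It has no interior maximum once $\rho$ is so small that $S(\theta^+_{c+\varepsilon,a})>\Lambda r^{2a-n}$. Letting $\varepsilon\to0$ and using (i) proves (ii).
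\end{proof}

For conic four-spheres of constant $\sigma_2$-curvature, the next formula appears in \cite{FW1}.

\begin{lemma}\label{lem:mass}
If $u\in\cH_b$, then $\int_{\Mo}S(u)=V(b)$. In particular $V(b)>0$.
\end{lemma}

\begin{proof}
For $v$ smooth near $\partial B_\rho$, let $\mu(v,\rho)=\int_{B_\rho}S(\tilde v)$, where $\tilde v$ is any smooth function equal to $v$ near $\partial B_\rho$. The invariance of $\kappa$ shows that this is well defined. If $v$ is admissible on a punctured ball, then $\mu(v,\rho)$ increases with $\rho$, and we put $\mu(v)=\lim_{\rho\to0}\mu(v,\rho)$. It is enough to prove that $\mu(u)=m(b_i)$ at $p_i$.

Rescaling $B_\rho$ to unit size and using the Euclidean case of \eqref{eq:radial}, we get $\mu(\theta^+_{c,1})=m(c)$. Next suppose that $v,w$ are admissible and $w-v\to+\infty$ at $p_i$. For large $C$, the admissible function $\rmax_1(v,w-C)$ equals $v$ near $\partial B_\rho$ and $w-C$ near $p_i$. So $\mu(w)\leq\mu(v,\rho)$ for every small $\rho$, and $\mu(w)\leq\mu(v)$. Comparing $u$ with $\theta^+_{b_i\pm\varepsilon,1}$ now gives $m(b_i-\varepsilon)\leq\mu(u)\leq m(b_i+\varepsilon)$.
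\end{proof}

\section{Envelopes and geodesics for conic potentials}

We first prove a converse to the last assertion of Lemma \ref{lem:mass}, by Demailly's method of mass concentration \cite{De1}.

\begin{proposition}\label{prop:model}
Suppose $b\in(0,2)^N$, $V(b)>0$ and $a\in(0,1]$. There is $\theta\in\cH_b$ such that $\theta-\theta^+_{b_i,a}$ is constant near each $p_i$.
\end{proposition}

\begin{proof}
Choose $b_i'\in(b_i,2)$ with $V(b')>0$. Near $p_i$ put $\vartheta=\theta^+_{b_i',1}$ and $\vartheta_j=\rmax_1(\vartheta,-j)$. Take $\rho,\delta>0$ so small that the sum of the numbers $(1+\delta)\mu(\vartheta,2\rho)$ over $Z$ is less than $\kappa$. Let $0\leq\chi\leq1$ be a cutoff equal to $1$ on the balls $B_\rho$ and supported in the balls $B_{2\rho}$. For large $j$, the integral of $\chi S(\vartheta_j)$ does not depend on $j$. Hence there is a constant $c>0$ such that
$$f_j=(1+\delta)\chi S(\vartheta_j)+c$$
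has integral $\kappa$ for all large $j$.

By Lemma \ref{lem:smooth}, solve $S(u_j)=f_j$ with $u_j$ vanishing at a fixed point of $\Mo$. On compact subsets of $\Mo$ the functions $f_j$ are eventually independent of $j$. So a subsequence of $u_j$ converges there smoothly to an admissible function $u$. Since $S(u_j)>S(\vartheta_j)$ on $B_\rho$, the maximum of $u_j-\vartheta_j$ on $\overline B_\rho$ is attained on the boundary. Therefore $u\leq b_i'\log r+C$ near $p_i$.

Replace $u$ on a small ball about each $p_i$ by $\rmax_1(u,\theta^+_{b_i,a}-C')$. For large $C'$ this equals $u$ near the boundary of the ball, and it equals $\theta^+_{b_i,a}-C'$ near $p_i$.
\end{proof}

\begin{lemma}\label{lem:AY}
Let $\theta\in\cH_b$ and $\beta>0$. Let $h\in C^\infty(\Mo)$ be positive, with $\log h$ bounded. There is $w\in\cH_b$ with $S(w)=e^{\beta(w-\theta)}hS(\theta)$.
\end{lemma}

\begin{proof}
The functions $\theta_j=\rmax_1(\theta,-j)$ are smooth and admissible on $M$. Choose positive $h_j\in C^\infty(M)$ equal to $h$ on an exhaustion of $\Mo$, with $|\log h_j|\leq\sup|\log h|$. Solve $S(w_j)=e^{\beta(w_j-\theta_j)}h_jS(\theta_j)$ on $M$. The touching principle gives $\beta|w_j-\theta_j|\leq\sup|\log h|$, and the local estimates give a convergent subsequence on $\Mo$.
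\end{proof}

Let $u\in\cH_b$ and $v\in\cH_c$, where $c_i\geq b_i$ for all $i$. Their \emph{rooftop envelope} is
$$P(u,v)=\sup\{w\in\cH_c:\ w\leq u,\ w\leq v\}.$$
The family contains $v-C$ for large $C$, and $P(u,v)$ is lower semicontinuous on $\Mo$. The next result replaces the partition formula of \cite[Section 3.2]{Da}. It requires neither regularity of the envelope nor a definition of its curvature. The proof uses Berman's zero temperature limit \cite{Ber}; see also \cite{GLZ}.

\begin{theorem}\label{thm:rooftop}
With $u,v$ as above, suppose that $S(u)\leq CS(v)$ for some $C$. Then
$$\int_{\{P(u,v)=u\}}S(u)+\int_{\{P(u,v)=v\}}S(v)\geq V(c).$$
\end{theorem}

\begin{proof}
Fix $\beta>0$. Lemma \ref{lem:AY}, with $\theta=v$ and $h=1+e^{\beta(v-u)}S(u)/S(v)$, gives $w\in\cH_c$ such that
\begin{equation}\label{eq:soft}
S(w)=e^{\beta(w-u)}S(u)+e^{\beta(w-v)}S(v).
\end{equation}
We claim that $w\leq u$. As $V(c)>0$, Proposition \ref{prop:model} provides $\theta'\in\cH_{c'}$ with $c_i'>c_i$ for all $i$. After subtracting a constant, $\theta'\leq w$. For $0<\eta<1$ put $w_\eta=(1-\eta)w+\eta\theta'\leq w$. Then $w_\eta-u$ tends to $-\infty$ at $Z$, so it has a maximum in $\Mo$. At the maximum point,
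$$S(u)\geq S(w_\eta)\geq(1-\eta)^kS(w)\geq(1-\eta)^ke^{\beta(w_\eta-u)}S(u).$$
Thus $w_\eta-u\leq-\frac k\beta\log(1-\eta)$ everywhere. Letting $\eta\to0$ proves the claim. The same argument gives $w\leq v$, so $w\leq P(u,v)$. By Lemma \ref{lem:mass},
$$V(c)=\int_{\Mo}S(w)\leq\int_{\Mo}e^{\beta(P(u,v)-u)}S(u)+\int_{\Mo}e^{\beta(P(u,v)-v)}S(v).$$
Now let $\beta\to\infty$ and use dominated convergence.
\end{proof}

From now on $b\in(0,1)^N$, so $e^{-nu}$ is integrable for $u\in\cH_b$. Whenever $e^{-nu}$ is integrable, put
$$L(u)=-\frac1n\log\int_Me^{-nu},\qquad\nu_u=\frac{e^{-nu}}{\int_Me^{-nu}}.$$

K\"ahler geodesics are Legendre transforms of envelopes \cite{DR,RWN}, and we turn this into a definition. A \emph{subgeodesic issuing from} $u\in\cH_b$ is a curve
$$u_t=\sup_{(w,\tau)\in\mathcal A}(w+\tau t),\qquad t\geq0.$$
Here $\mathcal A$ is a family of pairs in which $w\leq u$ is smooth and admissible on $\Mo$ and $|\tau|\leq T$ for a fixed $T$, and at least one pair has $w=u$. Then $u_0=u$, and $u_t(x)$ is convex and $T$-Lipschitz in $t$. By dominated convergence, the one-sided derivatives of $L(u_t)$ equal $\int\dot u_t\,d\nu_{u_t}$, where $\dot u_t$ is the corresponding one-sided derivative.

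The following is a conformal analogue of Berndtsson's theorem \cite{Bn}. Its first step is the Bochner argument behind Andrews' inequality, which was applied to geodesic convexity in \cite{GS}. We keep the remainder term in order to treat equality without regularity.

\begin{theorem}\label{thm:convex}
Along any subgeodesic, $t\mapsto L(u_t)$ is convex. If \eqref{eq:R} holds and this function is affine on $[0,1]$, then $\nu_{u_t}=\nu_u$ for all $t\in[0,1]$.
\end{theorem}

\begin{proof}
\emph{Step 1: convexity.} By Lindel\"of's theorem, a countable subfamily $(w_l,\tau_l)$ with $w_1=u$ has the same supremum on $\Mo\times[0,\infty)$. Set
$$u^j_t=\rmax_{1/j}(w_1+\tau_1t,\dots,w_j+\tau_jt,-j).$$
For bounded $t$ this equals $-j$ near $Z$, so it is smooth and admissible on $M$. Moreover
\begin{equation}\label{eq:trunc}
|u_t^j-\max(u,-j)|\leq Tt+1,
\end{equation}
and $u^j_t\to u_t$ on $\Mo$. By dominated convergence, $L_j(t):=L(u^j_t)\to L(u_t)$ and $\nu^j_t:=\nu_{u^j_t}\to\nu_{u_t}$.

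Fix $j$ and $t$. Let $f=\dot u^j_t-L_j'(t)$, solve $\Delta h=f$ for the metric $g_{u^j_t}$, and let $X=X^j_t$ be the gradient of $h$ for that metric. Evaluate the Hessian of $\rmax_{1/j}$ on the vector with entries $\tau_l+n\,dw_l(X)$ and last entry $0$. Together with Lemma \ref{lem:compose}, this gives
$$\ddot u^j_t+2n\,df(X)+\frac{n^2}{n-1}\Ric(g_{u_t^j})(X,X)\geq0.$$
Let $\cD X$ be the trace-free symmetric part of $\nabla X$. As an endomorphism it is conformally invariant, so it can be computed using $g$. Integration by parts and Bochner's formula give
$$\int df(X)\,d\nu^j_t=-\int f^2d\nu^j_t,\qquad\int\Ric(g_{u_t^j})(X,X)\,d\nu^j_t=\int\Big(\frac{n-1}nf^2-|\cD X|^2\Big)d\nu^j_t.$$
Since $L_j''=\int(\ddot u^j_t-nf^2)\,d\nu^j_t$, we conclude that
\begin{equation}\label{eq:deficit}
L_j''(t)\geq\frac{n^2}{n-1}\int|\cD X^j_t|^2d\nu^j_t.
\end{equation}
Hence $L(u_t)$ is convex.

\emph{Step 2: a uniform Korn inequality.} Assume \eqref{eq:R}. We claim that, for all large $j$ and all $t\in[0,1]$,
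\begin{equation}\label{eq:korn}
\|X^j_t\|_{L^2(g)}\leq C\|\cD X^j_t\|_{L^2(g)}.
\end{equation}
Otherwise, along a sequence $j\to\infty$, there are multiples $Y_j$ of $X^j_{t_j}$ with $\|Y_j\|_{L^2}=1$ and $\cD Y_j\to0$ in $L^2$. The identity
$$2\int_M|\cD Y|^2=\int_M\Big(|\nabla Y|^2+\big(1-\tfrac2n\big)(\operatorname{div}Y)^2-\Ric_g(Y,Y)\Big)$$
bounds $Y_j$ in $W^{1,2}$. A subsequence converges in $L^2$ to a nonzero conformal Killing field $Y$, which is smooth by ellipticity.

Since $4b_i<n$, we have $e^{-2u}\in L^2$. By \eqref{eq:trunc} we may assume that $\exp(-2u^j_{t_j})$ converges weakly in $L^2$ to a function $W$ with $C^{-1}e^{-2u}\leq W\leq Ce^{-2u}$. Write $\flat$ for duality with respect to $g$. The forms $\exp(-2u^j_{t_j})Y_j^\flat$ are exact, and they converge as currents on $M$ to $\alpha=WY^\flat$.

Suppose $Y(p_i)\neq0$. Wedging $d\alpha=0$ with $Y^\flat$ gives $Y^\flat\wedge dY^\flat=0$. By the Frobenius theorem, $Y^\flat=\lambda\,dy_1$ on a coordinate cube centered at $p_i$, with $\lambda$ smooth and positive. Then $d\alpha=0$ says that $\lambda W$ depends only on $y_1$. But $W$ is bounded where $(y_2,\dots,y_n)$ stays away from $0$, so it is essentially bounded near $p_i$. This contradicts $W\geq C^{-1}r^{-2b_i}$. Hence $Y$ vanishes on $Z$.

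The group of conformal transformations fixing $Z$ pointwise is compact. If $M$ is not the conformal sphere, this follows from the Ferrand--Obata theorem \cite{Fe,Ob}, which says that the whole conformal group is compact. On the sphere, M\"obius transformations fixing three points fix the center of the corresponding ideal triangle in hyperbolic space. Thus $Y$ preserves a smooth positive measure $\sigma$. It follows that $\int dh(Y)\,d\sigma=0$ for every smooth $h$, and so
$$\int_MW|Y|^2d\sigma=\int_M\alpha(Y)\,d\sigma=0.$$
This contradiction proves \eqref{eq:korn}.

\emph{Step 3: equality.} We have $\partial_t\nu^j_t=-nf\nu^j_t$. For $\chi\in C_c^\infty(\Mo)$ this gives $\frac d{dt}\int\chi\,d\nu^j_t=n\int d\chi(X^j_t)\,d\nu^j_t$. For $t\in[0,1]$, the densities of $\nu^j_t$ are uniformly bounded below on $M$, and uniformly bounded above on the support of $\chi$. So \eqref{eq:deficit} and \eqref{eq:korn} imply, for $0<s<t<1$,
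$$\Big|\int\chi\,d\nu^j_t-\int\chi\,d\nu^j_s\Big|^2\leq C_\chi\big(L_j'(t)-L_j'(s)\big).$$
If the convex functions $L_j$ converge to an affine function on $[0,1]$, the right side tends to zero. Hence $\nu_{u_t}=\nu_{u_s}$, and continuity in $t$ extends this to the endpoints.
\end{proof}

\section{The existence and uniqueness theorem}

In this section $b\in(0,1)^N$ and $V=V(b)$. If $u$ solves \eqref{eq:main}, Lemma \ref{lem:mass} gives $V>0$ and $\nu_u=e^{-nu}=S(u)/V$.

\subsection{The proof of Theorem \ref{thm:main}: uniqueness}\label{sec:unique}

Let $u_0,u_1$ be solutions and choose $T>\sup|u_0-u_1|$. Define
\begin{equation}\label{eq:geodesic}
P_\tau=P(u_0,u_1-\tau),\qquad u_t=\sup_{|\tau|\leq T}(P_\tau+\tau t).
\end{equation}
Since $P_{-T}=u_0$ and $P_T=u_1-T$, this is a subgeodesic that takes the given values at $t=0$ and $t=1$. Let $\dot u_0$ be its right derivative at $0$ and $\dot u_1$ its left derivative at $1$. From $u_t\geq P_\tau+\tau t$ we get
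\begin{equation}\label{eq:contact}
\{P_\tau=u_0\}\subset\{\dot u_0\geq\tau\},\qquad\{P_\tau=u_1-\tau\}\subset\{\dot u_1\leq\tau\}.
\end{equation}
The ratio $S(u_0)/S(u_1)$ is bounded, so Theorem \ref{thm:rooftop} applies and gives
$$\nu_{u_0}(\dot u_0\geq\tau)\geq1-\nu_{u_1}(\dot u_1\leq\tau)=\nu_{u_1}(\dot u_1>\tau).$$
Integrating over $\tau\in[-T,T]$, we obtain $\int\dot u_0\,d\nu_{u_0}\geq\int\dot u_1\,d\nu_{u_1}$. The convex function $L(u_t)$ is therefore affine on $[0,1]$. By Theorem \ref{thm:convex}, $\nu_{u_0}=\nu_{u_1}$, that is, $u_0=u_1$.

\subsection{The proof of Theorem \ref{thm:main}: necessity}

The argument is modeled on Fujita's volume bound for K\"ahler--Einstein Fano manifolds \cite{Fu}, with a ray built from envelopes as in \cite{RWN}. Let $u$ be a solution. Fix $i$, write $c=b_i$, and suppose for a contradiction that
$$V\geq V_0:=2-2m(c)=m(2-c)-m(c).$$
For $0\leq s<2-2c$, let $b^s$ be obtained from $b$ by replacing $b_i$ with $c+s$. Then $V(b^s)=V-m(c+s)+m(c)>0$. Define
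$$\psi_s=\sup\{w\in\cH_{b^s}:\ w\leq u\},\qquad u_t=\sup_{0\leq s<2-2c}(\psi_s+st).$$
This is a subgeodesic issuing from $\psi_0=u$.

Take $\theta\in\cH_{b^s}$ from Proposition \ref{prop:model}, with $a\leq n(1-b_j)$ for all $j$. Then $S(u)\leq CS(\theta)$ by \eqref{eq:barrier}. Apply Theorem \ref{thm:rooftop} to $u$ and $\theta+K$. The first contact set lies in $\{\psi_s=u\}$. The second lies in $\{\theta+K\leq u\}$, which decreases to the empty set as $K\to\infty$. Therefore
\begin{equation}\label{eq:velocity}
\nu_u(\dot u_0\geq s)\geq\nu_u(\psi_s=u)\geq1-\frac{m(c+s)-m(c)}V>0,\qquad0\leq s<2-2c.
\end{equation}
The symmetry of $m$ gives $\int_c^{2-c}m=2-2c$. Since $\dot u_0\geq0$, integrating \eqref{eq:velocity} yields
\begin{equation}\label{eq:slope}
\frac d{dt}\Big|_{t=0^+}L(u_t)\geq(1-c)\Big(2-\frac{V_0}V\Big)\geq1-c.
\end{equation}

On the other hand, Lemma \ref{lem:tip}(i) gives $\psi_s\leq(c+s)\log r+C$ on a fixed ball about $p_i$, with $C$ independent of $s$. For large $t$ we thus have $u_t\leq c\log r+C$ on the ball of radius $e^{-t}$ about $p_i$. Hence $\int e^{-nu_t}\geq C^{-1}e^{-n(1-c)t}$, that is,
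$$L(u_t)\leq(1-c)t+C.$$
By convexity and \eqref{eq:slope}, $L(u_t)$ is affine with slope $1-c$. Theorem \ref{thm:convex} then gives $u_t=u+(1-c)t$ almost everywhere, for each $t\in[0,1]$. So $\dot u_0=1-c$ almost everywhere. This contradicts \eqref{eq:velocity} for $1-c<s<2-2c$, and \eqref{eq:criterion} follows.

\subsection{The proof of Theorem \ref{thm:main}: existence}

Assume \eqref{eq:criterion}. Fix $x_0\in\Mo$ and $a\in(0,\frac12]$ with $3a\leq n(1-b_i)$ for all $i$. Let $\theta\in\cH_b$ be given by Proposition \ref{prop:model} with exponent $2a$, so that $S(\theta)$ is comparable to $r^{2a-n}$. For $v\in C^2(\Mo)$ we use the pointwise norm
$$|v|_2=|v|+r|\nabla v|+r^2|\nabla^2v|.$$
We first prescribe the measure $S(u)$.

\begin{proposition}\label{prop:CY}
Let $f\in C^2(\Mo)$ be positive, with $\int f=V$ and $|f^{1/k}|_2\leq\Lambda r^{(2a-n)/k}$. There is a unique bounded $v\in C^2(\Mo)$ with $v(x_0)=0$ such that $\theta+v$ is admissible and $S(\theta+v)=f$. It satisfies $|v|_2\leq C(\Lambda)$. On each compact set it satisfies a $C^{2,\alpha}$ estimate depending only on $\Lambda$ and on a local lower bound for $f$.
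\end{proposition}

\begin{proof}
Suppose first that $f$ is smooth. For $0<\beta\leq1$, Lemma \ref{lem:AY} gives $u_\beta\in\cH_b$ with
$$S(u_\beta)=e^{\beta(u_\beta-\theta)}\big(f+\beta S(\theta)\big).$$
Let $\theta^-\in C^\infty(\Mo)$ equal $\theta^-_{b_i,a}$ near each $p_i$. By Lemma \ref{lem:tip}(i), $u_\beta-\theta^-$ attains its supremum in a fixed compact subset of $\Mo$. At that point $S(u_\beta)\leq S(\theta^-)$. Since $\theta-\theta^-$ is bounded, it follows that $e^{\beta(u_\beta-\theta)}\leq C$ on $\Mo$, uniformly in $\beta$.

Theorem \ref{thm:local} and Lemma \ref{lem:tip}(ii) now bound $\osc(u_\beta-\theta)$ uniformly. As $\int S(u_\beta)=V$, we get $e^{\beta(u_\beta-\theta)}\to1$ uniformly when $\beta\to0$. After normalizing at $x_0$, a subsequence of $u_\beta-\theta$ converges to a solution $v$.

Apply Theorem \ref{thm:local} on balls about $x$ of radius comparable to $r(x)$, rescaled to unit size. This bounds $r|\nabla v|+r^2|\nabla^2v|$ in terms of $\Lambda$. Lemma \ref{lem:tip}(ii) then bounds $|v|$, and the Evans--Krylov theorem gives the last assertion. If $f$ is only $C^2$, approximate it in $C^2_{\rm loc}$ by smooth functions satisfying the hypotheses with $2\Lambda$, and pass to the limit.

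Finally, let $u=\theta+v$ and $u'=\theta+v'$ be two solutions. On a small ball about $p_i$ we have $S(\theta^+_{1,a})>f$. By Lemma \ref{lem:compose}, $u_\eta=(1-\eta)u'+\eta\theta^+_{1,a}$ satisfies $S(u_\eta)>f$ there for $0<\eta<1$. So $u_\eta-u$ has no interior maximum, and it tends to $-\infty$ at $p_i$. Letting $\eta\to0$, we see that $u'-u$ attains its supremum in $\Mo$. Since $\Gamma$ is convex, $u'-u$ satisfies a linear elliptic equation without zeroth order term. By the strong maximum principle it is constant, hence zero.
\end{proof}

Let $\ell=(1+|\log r|)^{1/2}$, and let $\mathcal B$ be the Banach space of $v\in C^2(\Mo)$ with $\|v\|=\sup\ell^{-1}|v|_2<\infty$. For $(t,v)\in[0,1]\times\mathcal B$ put
$$f_{t,v}=V\big(t\,\nu_{\theta+v}+(1-t)\,\nu_\theta\big).$$
On bounded subsets of $\mathcal B$ we have $e^{n|v|}\leq C_\varepsilon r^{-\varepsilon}$ for every $\varepsilon>0$. Also $e^{-n\theta}\leq Cr^{3a-n}$. On such subsets, therefore, $f_{t,v}$ satisfies the hypotheses of Proposition \ref{prop:CY} with a uniform $\Lambda$ and uniform local lower bounds. Let $\mathcal T(t,v)$ be the resulting solution.

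Since $\ell\to\infty$ at $Z$, the estimates of Proposition \ref{prop:CY} show that $\mathcal T$ maps bounded sets to relatively compact subsets of $\mathcal B$. The uniqueness statement then shows that $\mathcal T$ is continuous. The map $\mathcal T(0,\cdot)$ is constant. Fixed points of $\mathcal T(t,\cdot)$ are smooth by elliptic regularity, and for $t=1$ they give solutions of \eqref{eq:main} after adding a constant. By the Leray--Schauder theorem \cite[Theorem 11.6]{GT}, it remains to bound all fixed points in $\mathcal B$.

Let $v$ be a fixed point with $t>0$. Adding a suitable constant to $\theta+v$ gives $u\in\cH_b$ with
\begin{equation}\label{eq:path}
S(u)=e^{-nu}+\gamma e^{-n\theta},\qquad0\leq\gamma\leq C,\qquad\int_Me^{-nu}=tV\leq V.
\end{equation}
It suffices to prove a uniform lower bound for $u-\theta$. Indeed, Theorem \ref{thm:local} on rescaled balls then bounds $r|\nabla u|+r^2|\nabla^2u|$, and Lemma \ref{lem:tip}(ii) bounds $\osc(u-\theta)$.

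Suppose instead that $u_j$ solve \eqref{eq:path} and $\lambda_j=\inf(u_j-\theta)\to-\infty$. Choose $x_j$ with $(u_j-\theta)(x_j)\leq\lambda_j+1$, and put $\delta_j=e^{\lambda_j+\theta(x_j)}$, so that $\delta_j\to0$. After passing to a subsequence, one of two cases occurs.

\emph{Case 1: $r(x_j)/\delta_j\to\infty$.} Rescale $g$ by $\delta_j^{-2}$ and set
$$\tilde u_j(y)=u_j(\exp_{x_j}(\delta_jy))-\log\delta_j.$$
Then $\tilde u_j(0)\leq1$. Since $r|\nabla\theta|$ is bounded, $\tilde u_j\geq-o(1)$ on compact sets. After rescaling, the term $\gamma e^{-n\theta}$ in \eqref{eq:path} is $O(e^{n\lambda_j})$. By the local estimates, a subsequence converges to an admissible solution of $S(\tilde u)=e^{-n\tilde u}$ on $\RR^n$, of mass at most $V<2$. This contradicts Theorem \ref{thm:liouville}.

\emph{Case 2: $r(x_j)\leq C\delta_j$ and $x_j\to p_i$.} Write $c=b_i$ and $\varepsilon_j=e^{\lambda_j/(1-c)}$. As $\delta_j$ is comparable to $e^{\lambda_j}r(x_j)^c$, we have $r(x_j)\leq C\varepsilon_j$. Rescale $g$ by $\varepsilon_j^{-2}$ and set
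$$\tilde u_j(y)=u_j(\exp_{p_i}(\varepsilon_jy))-\log\varepsilon_j.$$
The functions $\tilde u_j-c\log|y|=u_j-c\log r-\lambda_j$ are uniformly bounded below. They are bounded above at the points corresponding to $x_j$, which stay in a bounded set. After rescaling, the term $\gamma e^{-n\theta}$ is $O(e^{n\lambda_j}|y|^{-nc})$, so $S(\tilde u_j)\leq C|y|^{-nc}$. By Theorem \ref{thm:local} and Lemma \ref{lem:tip}(ii), $\tilde u_j-c\log|y|$ is uniformly bounded on every ball.

A subsequence therefore converges to an admissible solution of $S(\tilde u)=e^{-n\tilde u}$ on $\RR^n\setminus\{0\}$, of mass at most $V$, with $\tilde u-c\log|y|$ bounded near $0$. By Theorem \ref{thm:liouville}, $\tilde u=\phi(s)$ with $s=\log|y|$, and \eqref{eq:radial} becomes
\begin{equation}\label{eq:ode}
m'(\phi')\,\phi''=|S^{n-1}|\,e^{n(s-\phi)}.
\end{equation}
Thus $\phi'$ never equals $0$ or $2$. As $\phi-cs$ is bounded near $-\infty$, it follows that $\phi'$ increases from $c$ to some $c_\infty\in(c,2]$. The function $e^{n(s-\phi)}$ is log-concave and integrable, so it tends to zero at both ends. Multiplying \eqref{eq:ode} by $1-\phi'$ and integrating gives
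$$\int_c^{c_\infty}(1-x)\big(x(2-x)\big)^{k-1}dx=0.$$
Hence $c_\infty(2-c_\infty)=c(2-c)$, so $c_\infty=2-c$. The mass of $\tilde u$ is then $m(2-c)-m(c)=2-2m(b_i)$, which exceeds $V$ by \eqref{eq:criterion}. This contradiction completes the proof of Theorem \ref{thm:main}.

\subsection{The proof of Theorem \ref{thm:onofri}}

There is a functional $I$ on $C^\infty(M)$ whose derivative at $w$ is the measure $S(w)$ \cite{BV,GS}. It satisfies $I(w+c)=I(w)+\kappa c$. Since admissible functions form a convex set, $I$ is Lipschitz on that set for the uniform norm.

Let $u_0,u_1$ be smooth and admissible on $M$, and let $T>\sup|u_0-u_1|$. Define $P_\tau$ and $u_t$ by \eqref{eq:geodesic}, with no cone points. Let $w_\tau$ solve \eqref{eq:soft} for the pair $u_0,u_1-\tau$. By Lemma \ref{lem:smooth} and the implicit function theorem, $w_\tau$ depends smoothly on $\tau$. Differentiating the integral of \eqref{eq:soft}, which is always $\kappa$, gives
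$$\frac d{d\tau}I(w_\tau)=-\int_Me^{\beta(w_\tau-u_1+\tau)}S(u_1)=\int_Me^{\beta(w_\tau-u_0)}S(u_0)-\kappa.$$
By the touching principle, $w_\tau\leq P_\tau$, and both $w_{-T}-u_0$ and $w_T-(u_1-T)$ are $O(1/\beta)$. Integrate over $[-T,T]$, let $\beta\to\infty$, and use \eqref{eq:contact}. We obtain
\begin{equation}\label{eq:energy}
I(u_1)-I(u_0)\leq-\kappa T+\int_{-T}^T\Big(\int_{\{\dot u_0\geq\tau\}}S(u_0)\Big)d\tau=\int_M\dot u_0\,S(u_0).
\end{equation}

Now take $u_0=\rmax_1(u,-j)$ and $u_1=u_0+v$, with $T>\sup|v|$ fixed. On $K_j=\{u>-j+2\}$ we have $u_0=u$. For large $j$ this set contains the support of $v$, so $u_1$ is admissible. Outside $K_j$, convexity in $t$ gives $\dot u_0\leq u_1-u_0=0$. Also $|\dot u_0|\leq T$, and $\nu_{u_0}\to\nu_u$ in total variation as $j\to\infty$. By \eqref{eq:energy} and Theorem \ref{thm:convex},
$$\frac1V\int_0^1\!\!\int_{\Mo}v\,S(u+tv)\,dt\leq\int_{K_j}\dot u_0\,d\nu_u=\int_M\dot u_0\,d\nu_{u_0}+o(1)\leq L(u_1)-L(u_0)+o(1).$$
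The right side tends to $L(u+v)-L(u)=-\frac1n\log\int e^{-nv}d\mathrm{vol}_{g_u}$, which proves the theorem.

\begin{thebibliography}{LSWZ}
\small
\setlength{\itemsep}{1pt}

\bibitem[Ber]{Ber} R. J. Berman, From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit, Math. Z. 291 (2019).

\bibitem[Bn]{Bn} B. Berndtsson, A Brunn--Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry, Invent. Math. 200 (2015).

\bibitem[BV]{BV} S. Brendle, J. Viaclovsky, A variational characterization for $\sigma_{n/2}$, Calc. Var. PDE 20 (2004).

\bibitem[CGY1]{CGY1} S.-Y. A. Chang, M. Gursky, P. Yang, An equation of Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature, Ann. of Math. 155 (2002).

\bibitem[CGY2]{CGY2} S.-Y. A. Chang, M. Gursky, P. Yang, An a priori estimate for a fully nonlinear equation on four-manifolds, J. Anal. Math. 87 (2002).

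\bibitem[CHY]{CHY} S.-Y. A. Chang, Z.-C. Han, P. Yang, Classification of singular radial solutions to the $\sigma_k$ Yamabe equation on annular domains, J. Differential Equations 216 (2005).

\bibitem[Ch]{Ch} S.-Y. S. Chen, Local estimates for some fully nonlinear elliptic equations, Int. Math. Res. Not. (2005).

\bibitem[Da]{Da} T. Darvas, Metric geometry of normal K\"ahler spaces, energy properness, and existence of canonical metrics, Int. Math. Res. Not. (2017).

\bibitem[DR]{DR} T. Darvas, Y. A. Rubinstein, Kiselman's principle, the Dirichlet problem for the Monge--Amp\`ere equation, and rooftop obstacle problems, J. Math. Soc. Japan 68 (2016).

\bibitem[De1]{De1} J.-P. Demailly, A numerical criterion for very ample line bundles, J. Differential Geom. 37 (1993).

\bibitem[De2]{De2} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.

\bibitem[FW1]{FW1} H. Fang, W. Wei, $\sigma_2$ Yamabe problem on conic 4-spheres, Calc. Var. PDE 58 (2019).

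\bibitem[FW2]{FW2} H. Fang, W. Wei, The $\sigma_2$ Yamabe problem on conic spheres II: boundary compactness of the moduli, Pacific J. Math. 311 (2021).

\bibitem[Fe]{Fe} J. Lelong-Ferrand, Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, Acad. Roy. Belg. Cl. Sci. M\'em. 39 (1971).

\bibitem[Fu]{Fu} K. Fujita, Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds, Amer. J. Math. 140 (2018).

\bibitem[GT]{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[GVW]{GVW} P. Guan, J. Viaclovsky, G. Wang, Some properties of the Schouten tensor and applications to conformal geometry, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[GW1]{GW1} P. Guan, G. Wang, Local estimates for a class of fully nonlinear equations arising from conformal geometry, Int. Math. Res. Not. (2003).

\bibitem[GW2]{GW2} P. Guan, G. Wang, Geometric inequalities on locally conformally flat manifolds, Duke Math. J. 124 (2004).

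\bibitem[GLZ]{GLZ} V. Guedj, C. H. Lu, A. Zeriahi, Plurisubharmonic envelopes and supersolutions, J. Differential Geom. 113 (2019).

\bibitem[GS]{GS} M. Gursky, J. Streets, A formal Riemannian structure on conformal classes and uniqueness for the $\sigma_2$-Yamabe problem, Geom. Topol. 22 (2018).

\bibitem[HLT]{HLT} Z.-C. Han, Y. Y. Li, E. Teixeira, Asymptotic behavior of solutions to the $\sigma_k$-Yamabe equation near isolated singularities, Invent. Math. 182 (2010).

\bibitem[He]{He} W. He, The Gursky--Streets equations, Math. Ann. 381 (2021).

\bibitem[LL]{LL} A. Li, Y. Y. Li, On some conformally invariant fully nonlinear equations, Comm. Pure Appl. Math. 56 (2003).

\bibitem[Li]{Li} Y. Y. Li, Conformally invariant fully nonlinear elliptic equations and isolated singularities, J. Funct. Anal. 233 (2006).

\bibitem[LSWZ]{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, A solution to Berndtsson's problem and uniqueness of twisted KE currents, arXiv:2609.18141.

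\bibitem[Liu]{Liu} Y. Liu, Existence of singular cscK metrics on klt varieties, arXiv:2611.40313.

\bibitem[LT]{LT} F. Luo, G. Tian, Liouville equation and spherical convex polytopes, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[Ob]{Ob} M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971).

\bibitem[RWN]{RWN} J. Ross, D. Witt Nystr\"om, Analytic test configurations and geodesic rays, J. Symplectic Geom. 12 (2014).

\bibitem[Tr]{Tr} M. Troyanov, Prescribing curvature on compact surfaces with conical singularities, Trans. Amer. Math. Soc. 324 (1991).

\bibitem[Vi]{Vi} J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, Duke Math. J. 101 (2000).

\end{thebibliography}
\end{document}
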